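# Long range behavior of nonlinear Schrödinger waves in random media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nonlinear Schrödinger equation on $\mathbb R^d$ with a real random potential that is white in range and statistically homogeneous in cross-range. The potential conserves the $L^2$ norm and may be arbitrarily weak. We prove that it nevertheless makes every wave asymptotically linear. Let $d\le4$, and let the nonlinearity $|u|^{p-1}u$ have either sign and power $1+\frac4{3d}<p<1+\frac4d$. Then for square integrable initial data of any size, the solution approaches almost surely a solution of the linear random equation, and the mean error decays algebraically. In particular, the solitons of the one dimensional cubic equation are destroyed with probability one. The lower bound on $p$ is optimal for $d\ge2$. The proof rests on a quantitative equipartition theorem for the linear equation, which we derive from the closed equations for its moments and from conservation of energy.

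**Key words.** Nonlinear Schrödinger equation, random media, conservative noise, equipartition, scattering.

**AMS subject classifications.** 35Q55, 35R60, 60H15, 35B40

## 1. Introduction

We study the behavior as $z\to\infty$ of waves that satisfy the Stratonovich equation

$$du=\tfrac i2\Delta u\,dz+i\lambda|u|^{p-1}u\,dz+iu\circ dB(z,x),\qquad x\in\mathbb R^d. \tag{1.1}$$

Here $\lambda\in\mathbb R$, and $B$ is a real Brownian field with stationary covariance in $x$. The equation models a beam that propagates along the range axis $z$ in a nonlinear medium with a random index of refraction. With $z$ read as time, it is the stochastic nonlinear Schrödinger equation with conservative multiplicative noise [11]. We call the conserved quantity $\int|u|^2dx$ the energy of the wave; it is also known as the mass.

We consider subcritical powers, $p<1+4/d$. In a homogeneous medium there are then two obstructions to asymptotically linear behavior, which is called scattering in the PDE literature. For $\lambda>0$ there are stable solitons of every energy [7]. For $p\le1+2/d$ and either sign, the nonlinearity decays too slowly along linear waves to be neglected [3, 17]. The one dimensional focusing cubic equation has both obstructions.

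Equation (1.1) has been studied from several directions. We refer to [11, 20] for well-posedness, to [12] for blow-up, and to [13] for simulations of solitons under noise. The closest results on long range behavior are the following. Herr, Röckner and Zhang [19] prove scattering in the defocusing case when the noise has finite total quadratic variation. They also prove it with high probability when the noise is large and does not conserve energy. Fan and Xu [14] obtain linear decay for small, spatially localized noise in $d\ge3$. Fan, Xu and Zhao [15] prove scattering under such noise for the defocusing critical equation in $d=3$, which also scatters without noise. For homogeneous noise, the linear equation was constructed in [10], its mean intensity spreads like $z^{3/2}$ [21], and its higher moments are analyzed in weak coupling limits in [2, 16, 18].

To our knowledge, these works leave open the basic questions about a fixed, statistically homogeneous medium. Can a soliton survive in it, or can the wave keep forming new ones? Does the nonlinearity eventually become negligible? If so, for which powers and how fast?

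We show that the answers depend on the number

$$\kappa=\frac{3d}{4}(p-1). \tag{1.2}$$

When $\kappa>1$, every wave of finite energy is almost surely asymptotically linear, with mean error $O(z^{1-\kappa})$. This covers all subcritical powers above $1+\frac4{3d}$ for $d\le4$, and those below $d/(d-2)$ for $d\geq5$. We assume no smallness, regularity or spatial decay of the data, and no lower bound on the strength of the noise. When $\kappa\le1$, $d\ge2$ and $\lambda\ne0$, no nonzero wave is asymptotically linear.

Our starting point is the argument by which Alonso and Borcea [1] reach the equipartition regime in random waveguides. In the diffusion limit their mean power matrices solve a closed system, and stay positive with fixed total trace. Conservation of energy makes the system dissipative, and irreducibility of the mode coupling identifies the undamped states. We apply these steps to moments of every order and to a continuum of modes. There is no spectral gap in this setting, so we replace the Perron–Frobenius theorem by an argument of Nash type [24]. Related inequalities for quantum Markov semigroups appear in [9, 23]. The resulting decay is uniform over all initial waves of given energy, and this uniformity lets us treat the nonlinear term as a source.

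The model is set up in section 2, and section 3 collects what we need about homogeneous media. We prove the equipartition theorem in section 4 and convert it to decay estimates in section 5. The main results are stated and proved in section 6, and summarized in section 7. Three technical proofs are in the appendices.

## 2. Setup

We write $\|\cdot\|_r$ for the norm of $L^r(\mathbb R^d)$ and $\|\cdot\|=\|\cdot\|_2$. Inner products are linear in the second argument. The free propagator is $U^o_z=e^{iz\Delta/2}$, and $N(u)=|u|^{p-1}u$. The positive constants $c,C$ may change from line to line. Throughout the paper

$$1<p<1+4/d,\qquad (d-2)p<d. \tag{2.1}$$

The second condition follows from the first when $d\le4$.

### 2.1. The random medium

The covariance $R$ is any real Schwartz function, not identically zero, of the form

$$R(x)=\int e^{ik\cdot x}\nu(dk),\qquad \nu(dk)=\widehat R(k)\,dk\ge0 .$$

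We let $\sigma=R(0)$. By continuity there is a ball $\mathcal O$ such that $\widehat R(k)\ge c$ and $k\cdot k'\ge c$ for all $k,k'\in\mathcal O$. Consequently

$$D(x):=\sigma-R(x)\ge c\min(1,|x|^2). \tag{2.2}$$

Choose an orthonormal basis $(\widehat e_l)$ of $L^2(\nu)$ with $\widehat e_l(-k)=\overline{\widehat e_l(k)}$. The functions $e_l(x)=\int e^{ik\cdot x}\widehat e_l(k)\nu(dk)$ are real, and $\sum_le_l(x)e_l(y)=R(x-y)$. We set $B(z,x)=\sum_le_l(x)\beta_l(z)$, with independent Brownian motions $\beta_l$ and filtration $\mathcal F_z$.

### 2.2. Translations in phase space

For $\zeta=(\xi,\eta)\in\mathbb R^{2d}$ define the unitary Weyl operator

$$W(\zeta)f(x)=e^{i\xi\cdot(x+\eta/2)}f(x+\eta).$$

With $\omega(\zeta,\zeta')=\eta\cdot\xi'-\xi\cdot\eta'$ we have

$$W(\zeta)W(\zeta')=e^{i\omega(\zeta,\zeta')/2}W(\zeta+\zeta'),\qquad U^o_zW(\xi,\eta)=W(\xi,\eta-z\xi)U^o_z. \tag{2.3}$$

Let $\phi(x)=\pi^{-d/4}e^{-|x|^2/2}$ and $\phi_\zeta=W(\zeta)\phi$. Then $|\langle\phi_\zeta,\phi_\theta\rangle|=e^{-|\zeta-\theta|^2/4}$, and Plancherel's theorem gives

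$$\int|\langle W(\zeta)f,g\rangle|^2d\zeta=(2\pi)^d\|f\|^2\|g\|^2,\qquad g=(2\pi)^{-d}\int\langle\phi_\zeta,g\rangle\phi_\zeta\,d\zeta. \tag{2.4}$$

### 2.3. Conservation of energy

Consider the linear Itô equation

$$dv=\big(\tfrac i2\Delta-\tfrac\sigma2\big)v\,dz+iv\,dB+f\,dz, \tag{2.5}$$

with a progressively measurable source $f$ whose paths lie in $L^1_{\rm loc}([0,\infty);L^2)$. Since $\sum_l\|e_lv\|^2=\sigma\|v\|^2$, this is an equation for $U^o_{-z}v(z)$ with bounded linear coefficients on $L^2$. It has a unique continuous solution. For solutions $v,v'$ with sources $f,f'$, Itô's formula gives

$$d\langle v,v'\rangle=\big(\langle f,v'\rangle+\langle v,f'\rangle\big)dz. \tag{2.6}$$

Thus an orthonormal basis stays orthonormal under the evolution with $f=0$. This defines a strongly continuous family of random isometries $U_z$, the linear propagator.

The Itô isometry gives

$$\mathbb E|\langle h,U_zg\rangle|^2=e^{-\sigma z}|\langle h,U^o_zg\rangle|^2+\int_0^z\!\!\int e^{-\sigma(z-s)}\,\mathbb E|\langle h,U^o_{z-s}e^{ik\cdot x}U_sg\rangle|^2\nu(dk)\,ds.$$

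Iterating and using (2.3), we obtain

$$\mathbb E|\langle h,U_zg\rangle|^2=\mathbb E|\langle h,W(Z)U^o_zg\rangle|^2,\qquad Z=\sum_j\big(k_j,(s_j-z)k_j\big), \tag{2.7}$$

where $(s_j,k_j)$ is a Poisson process on $[0,z]\times\mathbb R^d$ with intensity $ds\,\nu(dk)$.

Summing (2.7) over an orthonormal basis of vectors $g$ gives $\mathbb E\|U_z^*h\|^2=\|h\|^2$. Hence $U_z$ is almost surely unitary for each $z$. We put $U_{s,z}=U_zU_s^*$. By uniqueness, for fixed $s$ the process $(U_{s,s+t})_{t\ge0}$ is a copy of $(U_t)_{t\ge0}$ independent of $\mathcal F_s$. Moreover, (2.6) implies

$$v(z)=U_z\Big[v(0)+\int_0^zU_s^*f(s)\,ds\Big], \tag{2.8}$$

first for rational $z$ and then for all $z$ by continuity.

A *solution of* (1.1) is an adapted process $u$, continuous in $L^2$, that satisfies (2.5) with $f=i\lambda N(u)$ and has

$$A(z):=\int_0^z\|u(s)\|_{2p}^p\,ds=\int_0^z\|N(u(s))\|\,ds<\infty\qquad\text{for all }z<\infty.$$

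The following facts are proved by standard methods in appendix A.

**Proposition 2.1.** *There is $\gamma>0$ such that, for $T\le1$, solutions of* (2.5) *satisfy*

$$\mathbb E\int_0^T\|v\|_{2p}^p\,dz\le CT^\gamma\,\mathbb E\Big(\|v(0)\|+\int_0^T\|f\|\,dz\Big)^p. \tag{2.9}$$

*For each $g\in L^2$, equation* (1.1) *has a unique solution with $u(0)=g$. It satisfies $\|u(z)\|=\|g\|$ and has the strong Markov property. The law of $A$ is the same for the initial conditions $g$ and $W(\zeta)g$.*

## 3. Homogeneous media

We call $r\in(2,\infty)$ *admissible* if $2/q:=d(1/2-1/r)<1$. For such $r$ the Strichartz inequality [7] reads

$$\|U^o_\cdot g\|_{L^q(\mathbb R;L^r)}\le C\|g\|. \tag{3.1}$$

Condition (2.1) says that $r=2p$ is admissible and that its exponent $q$ exceeds $p$.

We measure the concentration of a wave in phase space by

$$\mathcal C(g)=\int|\langle\phi_\zeta,g\rangle|^4d\zeta .$$

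Its fourth root is a norm, invariant under the Weyl operators. By (2.4),

$$\mathcal C(g)\le(2\pi)^d\|g\|^2\sup_\zeta|\langle\phi_\zeta,g\rangle|^2\le(2\pi)^d\|g\|^4. \tag{3.2}$$

By (2.3), replacing $g$ with $U^o_\ell g$ has the same effect on $\mathcal C$ as replacing $\phi$ with $U^o_{-\ell}\phi$. Therefore

$$\big|\mathcal C(U^o_\ell g)^{1/4}-\mathcal C(g)^{1/4}\big|\le C\|U^o_{-\ell}\phi-\phi\|\,\|g\|. \tag{3.3}$$

If $w_j\rightharpoonup0$ in $L^2$, the functions $\zeta\mapsto\langle\phi_\zeta,w_j\rangle$ are bounded in $L^4$ and tend to zero pointwise. The Brezis–Lieb lemma [5] then gives

$$\mathcal C(\varphi+w_j)-\mathcal C(w_j)\to\mathcal C(\varphi)\qquad\text{for all }\varphi\in L^2. \tag{3.4}$$

The first lemma below, proved in appendix B, says that a wave of low concentration feels little nonlinearity over bounded ranges. The second says that a thin phase screen can always lower the concentration.

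**Lemma 3.1.** *If $(g_j)$ is bounded in $L^2$ and $\mathcal C(g_j)\to0$, then $\int_0^T\|U^o_zg_j\|_{2p}^p\,dz\to0$ for every $T<\infty$.*

**Lemma 3.2.** *For each $0\ne\varphi\in L^2$ there is a real Schwartz function $\psi=\sum_lc_le_l$, with $\sum_l c_l^2<\infty$, such that $\mathcal C(e^{i\psi}\varphi)<\mathcal C(\varphi)$. The operators $K_\ell=e^{i(\ell\Delta/2+\psi)}$ converge strongly to $e^{i\psi}$ as $\ell\to0$, and $K_\ell-U^o_\ell$ is compact for each $\ell>0$.*

*Proof.* Take a real $\psi_o\ne0$ whose Fourier transform is smooth and compactly supported in $\{\widehat R>0\}$. It has the required expansion. It is also real analytic, so $\partial_1^2\psi_o\neq0$ almost everywhere.

If $\varphi$ is smooth and compactly supported in $\{\partial_1^2\psi_o\ne0\}$, van der Corput's second derivative test in $x_1$ gives $\sup_\zeta|\langle\phi_\zeta,e^{iL\psi_o}\varphi\rangle|=O(L^{-1/2})$. By density the supremum tends to zero for every $\varphi\in L^2$. In view of (3.2) we can take $\psi=L\psi_o$ with $L$ large.

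Duhamel's formula gives, for Schwartz $h$ and for $w\in L^2$,

$$\|(K_\ell-e^{i\psi})h\|\le\tfrac\ell2\sup_{0\le t\le1}\|\Delta(e^{it\psi}h)\|,\qquad \|(K_\ell-U^o_\ell)w\|\le\frac1\ell\int_0^\ell\|\psi U^o_sw\|\,ds .$$

The first bound proves strong convergence. For compactness it suffices that $J:w\mapsto\psi U^o_sw$ be compact from $L^2$ to $L^2([0,\ell]\times\mathbb R^d)$. The operator $JJ^*$ has the operator valued kernel $\psi U^o_{s-s'}\psi$. Its part with $|s-s'|\ge\epsilon$ is Hilbert–Schmidt, because the kernel of $U^o_{s-s'}$ is bounded there. The rest has norm at most $2\epsilon\|\psi\|_\infty^2$. $\square$

## 4. Equipartition in the linear random medium

By (2.7), the mean energy spreads over a phase space box with sides $z^{1/2}$ in wave vector and $z^{3/2}$ in position. The box holds about $z^{2d}$ modes. We show that all the moments of a mode amplitude are as small as they would be if the energy were shared equally among these modes.

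**Theorem 4.1.** *For each integer $n\ge1$ there is $C_n$ such that, for all unit vectors $g,h\in L^2$ and all $z>0$,*

$$\mathbb E|\langle h,U_zg\rangle|^{2n}\le C_nz^{-2dn}.$$

The proof occupies this section. We fix $n$ and $g$, and no constant depends on $g$. For operators on $L^2(\mathbb R^{dn})$ we write $\|\cdot\|$ for the Hilbert–Schmidt norm.

### 4.1. The moment equations

Let $M(z)$ be the operator with kernel

$$M(z;x,y)=\mathbb E\prod_{j=1}^n(U_zg)(x_j)\overline{(U_zg)(y_j)}.$$

It is positive, and it has trace one by conservation of energy. Also $F_\pi M=M$, where $F_\pi$ is the unitary operator that permutes the $n$ variables by $\pi$. Itô's formula gives the closed equation of [10],

$$\partial_zM=\tfrac i2(\Delta_x-\Delta_y)M-VM,\qquad V(x,y)=\frac12\int\Big|\sum_je^{ik\cdot x_j}-\sum_je^{ik\cdot y_j}\Big|^2\nu(dk), \tag{4.1}$$

in the mild sense. Here $VM$ is the operator with kernel $V(x,y)M(z;x,y)$.

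Let $W_j(\zeta)$ act on the $j$th variable, and put $S(\zeta)=\sum_jW_j(\zeta)$. This operator has operator norm at most $n$. We have

$$VM=\frac12\int[S(-k,0),[S(k,0),M]]\,\nu(dk),\qquad \mathcal E(z):=-\frac d{dz}\|M\|^2=\int\|[S(k,0),M]\|^2\nu(dk). \tag{4.2}$$

Since $0\le V\le C$, it follows that $\|VM\|^2\le C\mathcal E$. We denote the dissipation over a unit range by $\mathcal D(s)=\int_s^{s+1}\mathcal E\,dz$.

### 4.2. Irreducibility

For $\boldsymbol\zeta=(\zeta_1,\dots,\zeta_n)\in\mathbb R^{2dn}$ let $W(\boldsymbol\zeta)=\prod_jW_j(\zeta_j)$. For an operator $H$ let $\Sigma(H)=\sum_\pi F_\pi HF_\pi^{-1}$. The next lemma is our form of the irreducibility condition in [1]. It says that a state which dissipates little almost commutes with every symmetrized translation.

**Lemma 4.2.** *For every $K$ there is $C_K$ such that*

$$\|[\Sigma(W(\boldsymbol\zeta)),M(s)]\|\le C_K\mathcal D(s)^{1/2}\qquad\text{for }|\boldsymbol\zeta|\le K,\ s\ge0 .$$

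*Proof.* Write $M=M(s)$, $\mathcal D=\mathcal D(s)$ and $\mu(\zeta)=\|[S(\zeta),M]\|$. The function $\mu$ is even, because $M$ is self-adjoint. By (2.3), $[S(\zeta),S(\theta)]=2i\sin(\omega(\zeta,\theta)/2)S(\zeta+\theta)$. The Jacobi identity therefore gives

$$|\sin(\omega(\zeta,\theta)/2)|\,\mu(\zeta+\theta)\le n\big(\mu(\zeta)+\mu(\theta)\big). \tag{4.3}$$

*Step 1: an integral bound near the origin.* For $0\le t\le1$ put $M^\sharp(t)=U^o_{-t}M(s+t)U^o_t$, with the free propagator on $\mathbb R^{dn}$. Equations (4.1), (4.2) and (2.3) give

$$\|M^\sharp(t)-M\|\le C\mathcal D^{1/2},\qquad \mathcal E(s+t)=\int\|[S(k,tk),M^\sharp(t)]\|^2\nu(dk).$$

Hence $\int_{\mathcal O}\mu(k,tk)^2dk\le C(\mathcal E(s+t)+\mathcal D)$.

Fix $t_o\in(0,1]$ with $t_ok\cdot k'\le1$ for $k,k'\in\mathcal O$. Choose $t_1\in[0,t_o/3]$ and $t_2\in[2t_o/3,t_o]$ with $\mathcal E(s+t_i)\le C\mathcal D$. For $\zeta=(k,t_1k)$ and $\theta=(k',t_2k')$ we have $|\omega(\zeta,\theta)|=(t_2-t_1)k\cdot k'\in[c,1]$. The linear map $(k,k')\mapsto\zeta+\theta$ and its inverse are uniformly bounded. Integrating (4.3) over $\mathcal O\times\mathcal O$, we find a point $\zeta_o$ and a fixed radius $\rho\le1$ such that

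$$\int_{|\theta-\zeta_o|\le2\rho}\mu(\theta)\,d\theta\le C\mathcal D^{1/2}.$$

Now let $|\zeta|\le\rho$. Apply (4.3) to the pair $(\zeta+\theta,-\theta)$ and integrate over $|\theta-\zeta_o|\le\rho$. The argument of the sine is linear in $\theta$, with gradient of length $|\zeta|/2$. The integral of the modulus of the sine is thus at least $c|\zeta|$, and $\mu(\zeta)\le C\mathcal D^{1/2}/|\zeta|$. Since $2d\ge2$, we conclude that

$$\int_{|\zeta|\le\rho}\mu(\zeta)\,d\zeta\le C\mathcal D^{1/2}. \tag{4.4}$$

*Step 2: a pointwise bound.* The operators $w_j=W_j(\theta)$ commute, and $\prod_i(1-w_i^{-1}w_j)=0$ for each $j$. Expand the product, multiply on the right by $W_j(\zeta)$ and sum over $j$. This gives

$$S(\zeta)=\sum_{l=1}^n(-1)^{l-1}e^{il\omega(\theta,\zeta)/2}E_l\,S(\zeta+l\theta),$$

where $E_l$ is the $l$th elementary symmetric polynomial in $w_1^{-1},\dots,w_n^{-1}$. By Newton's identities, $E_l$ is a fixed polynomial in $S(-\theta),\dots,S(-l\theta)$. The Leibniz rule for commutators yields

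$$\mu(\zeta)\le C\sum_{l=1}^n\big(\mu(\zeta+l\theta)+\mu(l\theta)\big).$$

Averaging over $|\theta|\le\rho/2n$ and using (4.4), we get $\mu\le C\mathcal D^{1/2}$ on the ball of radius $\rho/2$. The choice $\theta=-\rho\zeta/(2n|\zeta|)$ extends such a bound from any radius $K\ge\rho/2$ to $K+\rho/2n$. Thus $\mu(\zeta)\le C_K\mathcal D^{1/2}$ for $|\zeta|\le K$, for every $K$.

*Step 3: symmetrized products.* Let $S(\zeta_1,\dots,\zeta_l)$ be the sum of $W_{j_1}(\zeta_1)\cdots W_{j_l}(\zeta_l)$ over distinct indices. Then

$$S(\zeta_1,\dots,\zeta_l)=S(\zeta_1)S(\zeta_2,\dots,\zeta_l)-\sum_{j=2}^le^{i\omega(\zeta_1,\zeta_j)/2}S(\zeta_2,\dots,\zeta_1+\zeta_j,\dots,\zeta_l).$$

By induction, $\Sigma(W(\boldsymbol\zeta))=S(\zeta_1,\dots,\zeta_n)$ is a polynomial with bounded coefficients in the operators $S(\sum_{j\in I}\zeta_j)$, $I\subset\{1,\dots,n\}$. Step 2 and the Leibniz rule complete the proof. $\square$

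### 4.3. Removal of the permutation symmetry

Lemma 4.2 fails without the symmetrization, because the medium cannot distinguish the $n$ copies of the wave. We deal with this by an algebraic device, known as Galois coordinates [8] or a quasi-basis [27].

**Lemma 4.3.** *There are finitely many operators $X_i,Y_i$, each a finite linear combination of the $W(\boldsymbol\zeta)$, such that $\sum_iX_iY_i=I$ and $\sum_iX_iF_\pi Y_i=0$ for all $\pi\ne{\rm id}$.*

*Proof.* Maps of the form $H\mapsto\sum_iX_iHY_i$ are closed under composition and linear combination. Let $w$ be multiplication by $e^{i\sum_j\xi_j\cdot x_j}$, with distinct $\xi_j$, and let $w_\pi=F_\pi wF_\pi^{-1}$. Compose the maps $H\mapsto w_\tau H-Hw$ over all permutations $\tau\ne{\rm id}$. The result sends $F_\pi$ to $\prod_{\tau\ne{\rm id}}(w_\tau-w_\pi)F_\pi$.

This vanishes for $\pi\ne{\rm id}$. For $\pi={\rm id}$ it is multiplication by a nonzero trigonometric polynomial. Some finite combination of translates of that polynomial is a single exponential, and translation is conjugation by a Weyl operator. It remains to multiply by the inverse of the exponential. $\square$

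The characteristic function of a Hilbert–Schmidt operator $H$ is

$$\chi_H(\xi,\eta)=\int e^{i\xi\cdot y}H(y+\eta/2,y-\eta/2)\,dy,\qquad \xi,\eta\in\mathbb R^{dn}.$$

It satisfies $\int|\chi_H|^2=(2\pi)^{dn}\|H\|^2$. It equals $\operatorname{tr}(W(\xi,\eta)H)$ when $H$ has trace class, so $|\chi_M|\le1$. Let $\Pi_\delta$ be the orthogonal projection that restricts $\chi_H$ to $\{|\xi|\le1,\ |\eta|\le\delta\}$.

**Lemma 4.4.** *Let $0<\delta\le1/4$ and $\mathcal R(s)^2=\delta^{-2}\mathcal D(s)+\delta^d\|M(s)\|^2$. At every range $s$, with $C$ independent of $\delta$,*

$$\|(\Pi_{4\delta}-\Pi_\delta)M\|\le C\mathcal R,\qquad\|M\|\le n!\,\|\Pi_\delta M\|+C\mathcal R .$$

*Proof.* Lemma 4.3 implies $\sum_jX_j\Sigma(Y_jH)=H=\sum_i\Sigma(HX_i)Y_i$ for every bounded $H$. Set $\widetilde M=\sum_iX_iMY_i$. These identities and $F_\pi M=M$ give

$$[H,\widetilde M]=\sum_{i,j}X_j\,[\Sigma(Y_jHX_i),M]\,Y_i,\qquad \sum_\pi F_\pi\widetilde M=M+\sum_i[\Sigma(X_i),M]\,Y_i .$$

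By the first formula and Lemma 4.2, $\|[W(\boldsymbol\theta),\widetilde M]\|^2\le C\mathcal D$ for $|\boldsymbol\theta|\le1$. Conjugation by $W(\boldsymbol\theta)$ multiplies a characteristic function at $\boldsymbol\zeta$ by $e^{-i\omega(\boldsymbol\theta,\boldsymbol\zeta)}$. Averaging over $\boldsymbol\theta$, we obtain

$$\int\min(1,|\boldsymbol\zeta|^2)\,|\chi_{\widetilde M}(\boldsymbol\zeta)|^2d\boldsymbol\zeta\le C\mathcal D .$$

Together with the second formula, this shows that $M'=\Pi_\delta\widetilde M$ satisfies

$$\Big\|M-\sum_\pi F_\pi M'\Big\|\le C\delta^{-1}\mathcal D^{1/2},\qquad\|M'\|\le C\|M\|. \tag{4.5}$$

Next let $\pi\ne{\rm id}$, and let $H,H'$ lie in the range of $\Pi_{4\delta}$. Their kernels vanish for $|x-y|>4\delta$. Hence the kernels of $H$ and $F_\pi H'$ overlap only where $|x_i-x_j|\le8\delta$, for a fixed pair $i\ne j$. For each $\eta$, the function $x\mapsto H(x,x-\eta)$ has spectrum in the unit ball. By Bernstein's inequality in $x_i$, the part of $H$ in the overlap has norm at most $C\delta^{d/2}\|H\|$. Thus $\|\Pi_{4\delta}F_\pi H'\|\le C\delta^{d/2}\|H'\|$.

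With (4.5) this gives $\|\Pi_{4\delta}M-M'\|\le C\mathcal R$. Applying $\Pi_{4\delta}-\Pi_\delta$ proves the first claim. Applying $\Pi_\delta$ gives $\|M'\|\le\|\Pi_\delta M\|+C\mathcal R$, and the second claim follows from (4.5). $\square$

### 4.4. Proof of Theorem 4.1

Let $T\ge16$ and $\delta=T^{-1/2}$. Equation (4.1) reads

$$(\partial_z-\xi\cdot\nabla_\eta)\chi_M=-\chi_{VM}.$$

Taking the commutator with $W_j(-k,0)$ shifts a characteristic function in $\xi_j$ and multiplies it by $-2i\sin(k\cdot\eta_j/2)$. Therefore (4.2) implies

$$\Big(\int_{|\eta|\le4\delta}|\chi_{VM}|^2\Big)^{1/2}\le C\delta\int|k|\,\|[S(k,0),M]\|\,\nu(dk)\le C\delta\,\mathcal E^{1/2}. \tag{4.6}$$

Suppose that $|\eta|\le\delta$ and $T^{-3/2}\le|\xi|\le1$, and put $t_\xi=3\delta/|\xi|\le3T$. Then $2\delta\le|\eta-t_\xi\xi|\le4\delta$. Integration along the characteristic gives

$$|\chi_M(s,\xi,\eta)|^2\le2|\chi_M(s+t_\xi,\xi,\eta-t_\xi\xi)|^2+6T\int_0^{3T}\mathbf 1_{|\eta-t\xi|\le4\delta}\,|\chi_{VM}(s+t,\xi,\eta-t\xi)|^2dt .$$

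Integrate over these $(\xi,\eta)$ and over $s\in[b,b+T]$. For fixed $\xi$, the shifts in $(s,\eta)$ preserve measure. The first term is then controlled by the first bound in Lemma 4.4, and the second by (4.6).

The remaining set $\{|\xi|<T^{-3/2},\ |\eta|\le\delta\}$ has volume $CT^{-2dn}$, and there we use $|\chi_M|\le1$. The second bound in Lemma 4.4 now yields

$$\int_b^{b+T}\|M\|^2ds\le CT^{1-2dn}+C\int_b^{b+4T}\big(\mathcal R^2+T\mathcal E\big)ds .$$

The function $P(z)=\|M(z)\|^2\le1$ is nonincreasing, with derivative $-\mathcal E$. Hence

$$P(b+5T)\le CT^{-2dn}+C\big[P(b)-P(b+5T)\big]+CT^{-d/2}P(b).$$

It follows that there are $\vartheta<1$ and $T_o$ such that

$$P(b+5T)\le\vartheta P(b)+CT^{-2dn}\qquad\text{for }T\ge T_o,\ b\ge0 .$$

Choose an integer $l$ with $\vartheta^l\le2^{-2dn-1}$. Iterate $l$ times from $b=z/2$, with $T=z/(10l)$. For $z\ge10lT_o$ we obtain

$$z^{2dn}P(z)\le\tfrac12(z/2)^{2dn}P(z/2)+C,$$

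and therefore $P(z)\le Cz^{-2dn}$ for all $z>0$.

Finally, write $M_g$ for $M$, and let $\mathcal T_z$ be the semigroup of (4.1). Its adjoint acts on kernels by $\mathcal T_z^*H=\overline{\mathcal T_z\overline H}$. Consequently

$$\mathbb E|\langle h,U_zg\rangle|^{2n}=\big\langle\mathcal T_{z/2}^*M_h(0),M_g(z/2)\big\rangle\le\|M_{\bar h}(z/2)\|\,\|M_g(z/2)\|\le Cz^{-2dn}.\qquad\square$$

## 5. Decay of the linear wave

We first estimate the locally averaged intensity, and then the field itself. For $2\le r<\infty$ let

$$[v]_r=\big\|\phi^2*|v|^2\big\|_{r/2}^{1/2}\le C\|v\|,\qquad\alpha(r)=\frac{3d}2\Big(\frac12-\frac1r\Big).$$

**Lemma 5.1.** *For $s\ge1$ and $0\le t\le s$ we have $\big(\mathbb E[U^o_tU_sg]_r^r\big)^{1/r}\le C_rs^{-\alpha(r)}\|g\|$.*

*Proof.* Partition phase space into boxes $\Box_J$, $J=(J_1,J_2)\in\mathbb Z^d\times\mathbb Z^d$, with sides $s^{1/2}$ in $\xi$ and $s^{3/2}$ in $\eta$. Let $G(\theta)=\langle\phi_\theta,U^o_{s+t}g\rangle$, and define

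$$g_J=(2\pi)^{-d}\,U^o_{-s-t}\int_{\Box_J}G(\theta)\phi_\theta\,d\theta,\qquad a_J=\|G\|_{L^2(\Box_J)} .$$

By (2.4), $g=\sum_Jg_J$, $\|g_J\|\le Ca_J$ and $\sum_Ja_J^2=(2\pi)^d\|g\|^2$.

Fix $\zeta\in\Box_I$ and put $\Xi_J=\langle\phi_\zeta,U^o_tU_sg_J\rangle$. Theorem 4.1 bounds each norm $(\mathbb E|\Xi_J|^{2n})^{1/2n}$ by $C_ns^{-d}a_J$.

To get decay in $I-J$, we use (2.7) and (2.3). They give $\mathbb E|\Xi_J|^2=\mathbb E|\langle\phi_\zeta,W(Z)U^o_{s+t}g_J\rangle|^2$, where $Z=\sum_{s_j\le s}(k_j,(s_j-s-t)k_j)$. We show in appendix C that for every $L$

$$\mathbb E\,e^{-|(\xi,\eta)-Z|^2/4}\le C_Ls^{-2d}\big(1+s^{-1/2}|\xi|+s^{-3/2}|\eta|\big)^{-L}. \tag{5.1}$$

By the Cauchy–Schwarz inequality,

$$\mathbb E|\Xi_J|^2\le C\int_{\Box_J}|G(\theta)|^2\,\mathbb E\,e^{-|\zeta-\theta-Z|^2/4}d\theta\le C_Ls^{-2d}a_J^2(1+|I-J|)^{-L}.$$

Interpolate this with a moment of order $2n>r$, and take $L$ large. We get $(\mathbb E|\Xi_J|^r)^{1/r}\le Cs^{-d}a_J(1+|I-J|)^{-2d-1}$. Summing over $J$, we find that $v=U^o_tU_sg$ satisfies

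$$\big(\mathbb E|\langle\phi_\zeta,v\rangle|^r\big)^{1/r}\le s^{-d}b_I\quad(\zeta\in\Box_I),\qquad\text{with }\sum_Ib_I^2\le C\|g\|^2 .$$

Now $(\phi^2*|v|^2)(-\eta)=(2\pi)^{-d}\int|\langle\phi_{(\xi,\eta)},v\rangle|^2d\xi$. Minkowski's inequality in $\xi$, followed by integration in $\eta$, gives

$$\mathbb E[v]_r^r\le Cs^{3d/2}\sum_{I_2}\Big(s^{-3d/2}\sum_{I_1}b_I^2\Big)^{r/2}\le Cs^{-r\alpha(r)}\|g\|^r.\qquad\square$$

**Theorem 5.2.** *Let $r$ be admissible. For all $g\in L^2$ and $z>0$,*

$$\big(\mathbb E\|U_zg\|_r^r\big)^{1/r}\le Ce^{Cz}\|U^o_zg\|_r, \tag{5.2}$$

$$\big(\mathbb E\|U_zg\|_r^r\big)^{1/r}\le Ce^{-cz}\|U^o_zg\|_r+C(1+z)^{-\alpha(r)}\|g\|. \tag{5.3}$$

*Proof.* Fix $z$ with $\|U^o_zg\|_r<\infty$. The process $v_s=U^o_{z-s}U_sg$, $0\le s\le z$, satisfies

$$v_s=e^{-\sigma s/2}U^o_zg+i\sum_l\int_0^se^{-\sigma(s-s')/2}\,U^o_{z-s'}(e_lU_{s'}g)\,d\beta_l(s').$$

By Parseval's identity and (2.3), $\sum_l|U^o_{z-s}(e_lU_sg)|^2=\nu_{z-s}*|v_s|^2$, where $\nu_t(x)=t^{-d}\widehat R(x/t)$. Put $Y(s)=(\mathbb E\|v_s\|_r^r)^{2/r}$. Burkholder's inequality at almost every $x$ and Minkowski's inequality give

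$$Y(s)\le2e^{-\sigma s}Y(0)+C\int_0^se^{-\sigma(s-s')}\Big(\mathbb E\big\|\nu_{z-s'}*|v_{s'}|^2\big\|_{r/2}^{r/2}\Big)^{2/r}ds'. \tag{5.4}$$

The convolution obeys two bounds:

$$\|\nu_t*|v|^2\|_{r/2}\le\sigma\|v\|_r^2,\qquad\|\nu_t*|v|^2\|_{r/2}\le C\big(1+t^{-d(1-2/r)}\big)[v]_r^2 .$$

The first is Young's inequality. For the second, apply Young's inequality on unit cubes $Q$ and then on their indices. This bounds the norm by $C\sum_Q\|\nu_t\|_{L^{r/2}(Q)}\,\big(\sum_Q\|v\|^r_{L^2(Q)}\big)^{2/r}$, which gives the claim.

The second bound shows that $Y$ is bounded on compact subsets of $[0,z)$. The first bound and Gronwall's lemma then give $Y(s)\le Ce^{Cs}Y(0)$ for $s<z$. By (5.4) the same holds at $s=z$, which is (5.2).

Next use the first bound in (5.4) at $s=z$, and substitute (5.4) again, this time with the second bound. We obtain

$$Y(z)\le C(1+z)e^{-\sigma z}Y(0)+C\int_0^zt\,e^{-\sigma t}\big(1+t^{-d(1-2/r)}\big)\big(\mathbb E[U^o_tU_{z-t}g]_r^r\big)^{2/r}dt .$$

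The weight is integrable because $r$ is admissible. When $z\ge2$ and $t\le z/2$ we apply Lemma 5.1, and otherwise we use $[v]_r\le C\|v\|$. This proves (5.3). $\square$

## 6. Cumulative effect of the medium on nonlinear waves

We now state the main results. Recall that (2.1) is in force and that $\kappa$ is given by (1.2).

**Theorem 6.1.** *Let $p>1+\frac4{3d}$, $\lambda\in\mathbb R$ and $m>0$. There are $c,C>0$, depending only on $d,p,\lambda,R$ and $m$, such that every solution of* (1.1) *with $\|u(0)\|\le m$ has the following properties.*

(i) $\displaystyle\ \mathbb E\exp\Big(c\int_0^\infty\|u\|_{2p}^p\,ds\Big)\le C\ $ *and* $\displaystyle\ \mathbb E\int_z^\infty\|u\|_{2p}^p\,ds\le C(1+z)^{1-\kappa}$.

(ii) *There is a random $u_+\in L^2$ such that $\|u(z)-U_zu_+\|\to0$ almost surely, and*

$$\mathbb E\sup_{s\ge z}\|u(s)-U_su_+\|\le C(1+z)^{1-\kappa}.$$

(iii) *No energy remains trapped:*

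$$\mathbb E\sup_{y\in\mathbb R^d}\|u(z)\|_{L^2(|x-y|<1)}\le C(1+z)^{-\min(\kappa-1,\,d/2)}.$$

**Theorem 6.2.** *Let $p\le1+\frac4{3d}$ and $p<2$; the latter is automatic when $d\ge2$. If $\lambda\ne0$ and $u(0)\ne0$, then almost surely there is no $u_+\in L^2$ with $\|u(z)-U_zu_+\|\to0$.*

**Discussion.** For the one dimensional cubic equation $\kappa=3/2$, so all the rates in Theorem 6.1 are $z^{-1/2}$. The initial wave may be a soliton or a train of solitons, and the supremum in (iii) rules out solitons that wander off along random paths. No logarithmic phase correction is needed in (ii), in contrast with the homogeneous medium. The threshold moves from $1+\frac2d$ to $1+\frac4{3d}$ because the beam width grows like $z^{3/2}$ instead of $z$.

The proof has two parts. A wave of low concentration has a good chance of dispersing for good, whatever its energy. A concentrated wave meets, with positive probability, a thin layer of the medium that lowers its concentration. We organize the second part as a minimal counterexample argument, in the spirit of [22]. The use of a controlled trajectory to produce an event of positive probability follows [12], where it leads to blow-up.

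In sections 6.1–6.3 we assume $\kappa>1$, and all initial data satisfy $\|g\|\le m$. We write $\mathbb P_g,\mathbb E_g$ when $u(0)=g$, and put $\tau(y)=\inf\{z:A(z)\ge y\}$.

### 6.1. Waves of low concentration

Since $p\,\alpha(2p)=\kappa$, estimates (5.3) and (3.1) give

$$\Lambda(z):=\sup_{\|h\|=1}\mathbb E\int_z^\infty\|U_th\|_{2p}^p\,dt\le C(1+z)^{1-\kappa}. \tag{6.1}$$

In a homogeneous medium this supremum is infinite, by scaling. Fix $y_o>0$ such that $2^{p-1}|\lambda|^py_o^{p-1}\Lambda(0)\le2^{-\kappa}$, and set

$$G_g(z)=\mathbb E_g\int_z^\infty\mathbf 1_{t<\tau(y_o)}\,dA(t)\le y_o .$$

**Lemma 6.3.** *We have $G_g(z)\le C(1+z)^{1-\kappa}$. Moreover, there is $b>0$ such that $\mathcal C(g)\le b$ implies $\mathbb P_g(A(\infty)\le y_o)\ge1/2$.*

*Proof.* Let $h_s=N(u(s))/\|N(u(s))\|$ where this is defined, and $h_s=0$ otherwise. By (2.8),

$$u(t)=U_tg+i\lambda\int_0^tU_{s,t}h_s\,dA(s).$$

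For $t<\tau(y_o)$, Hölder's inequality with respect to $dA$ gives

$$\|u(t)\|_{2p}^p\le2^{p-1}\|U_tg\|_{2p}^p+2^{p-1}|\lambda|^py_o^{p-1}\int_0^t\mathbf 1_{s<\tau(y_o)}\|U_{s,t}h_s\|_{2p}^p\,dA(s).$$

The indicator, the vector $h_s$ and the density of $dA(s)$ are $\mathcal F_s$ measurable, while $U_{s,\cdot}$ is independent of $\mathcal F_s$. Integrating over $t\ge z$ and taking expectations, we obtain

$$G_g(z)\le2^{p-1}\mathbb E\int_z^\infty\|U_tg\|_{2p}^p\,dt+\frac{2^{-\kappa}}{\Lambda(0)}\,\mathbb E_g\int_0^{\tau(y_o)}\Lambda\big((z-s)_+\big)\,dA(s). \tag{6.2}$$

Splitting the last integral at $z/2$ gives $G_g(z)\le C\Lambda(z/2)+2^{-\kappa}G_g(z/2)$. Multiply by $(1+z)^{\kappa-1}$ and take the supremum over a bounded interval $[0,z_1]$. The last term is at most half of this supremum, which proves the first claim.

At $z=0$, (6.2) gives $G_g(0)\le2^p\,\mathbb E\int_0^\infty\|U_tg\|_{2p}^p\,dt$. By (5.2), for every $T$,

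$$y_o\,\mathbb P_g(\tau(y_o)<\infty)\le G_g(0)\le Ce^{CT}\int_0^T\|U^o_tg\|_{2p}^p\,dt+2^pm^p\Lambda(T).$$

Choose $T$ large, and then $b$ small according to Lemma 3.1. $\square$

### 6.2. Waves of arbitrary concentration

**Lemma 6.4.** *There is an integer $j_o$ such that $\mathbb P_g(A(\infty)\le j_o)\ge1/j_o$ whenever $\|g\|\le m$.*

*Proof.* Call $b$ *good* if the statement holds, for some $j_o$, under the additional restriction $\mathcal C(g)\le b$. Let $b_*$ be the supremum of the good numbers. It is positive by Lemma 6.3. By (3.2) it suffices to show that $b_*=\infty$, so suppose that it is finite. Then there are $g_j$ with

$$\mathcal C(g_j)\le b_*+1/j,\qquad\mathbb P_{g_j}(A(\infty)\le j)<1/j . \tag{6.3}$$

Every $b<b_*$ is good, so $\mathcal C(g_j)\to b_*$.

*Step 1: choice of a screen.* Applying a Weyl operator to $g_j$ does not affect (6.3). By (3.2) we may therefore assume $|\langle\phi,g_j\rangle|\ge c$ for large $j$. Along a subsequence, $g_j=\varphi+w_j$ with $\varphi\ne0$ and $w_j\rightharpoonup0$. Take $\psi=\sum_lc_le_l$ from Lemma 3.2. Two applications of (3.4) show that $g_j'=e^{i\psi}\varphi+w_j$ satisfies

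$$\mathcal C(g_j')\to b_1:=b_*-\mathcal C(\varphi)+\mathcal C(e^{i\psi}\varphi)<b_* .$$

The strong convergence and compactness in Lemma 3.2 give

$$\lim_{\ell\to0}\limsup_{j\to\infty}\|K_\ell g_j-U^o_\ell g_j'\|=0 . \tag{6.4}$$

*Step 2: the medium imitates the screen.* For $0<\ell\le1$ define a probability measure $\mathbb Q$ by

$$\frac{d\mathbb Q}{d\mathbb P}=\exp\Big(\frac1\ell\sum_lc_l\beta_l(\ell)-\frac1{2\ell}\sum_lc_l^2\Big).$$

By the Cameron–Martin theorem, $B(z)-z\psi/\ell$ is a Brownian field with covariance $R$ under $\mathbb Q$, for $z\le\ell$. The solution $u_j$ issued from $g_j$ satisfies (2.5) for this field, with source $i\lambda N(u_j)+i\psi u_j/\ell$. Cut the source off at $\tau(1)$ and apply (2.9). This gives

$$\mathbb E_{\mathbb Q}\min(A(\ell),1)\le C\ell^\gamma\big(m+|\lambda|+m\|\psi\|_\infty\big)^p .$$

Duhamel's formula for the unitary group of $\frac12\Delta+\psi/\ell$ gives

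$$\|u_j(\ell)-K_\ell g_j\|\le|\lambda|A(\ell)+\sigma m\ell/2+\|I_j\|,$$

where $I_j$ is a stochastic integral with $\mathbb E_{\mathbb Q}\|I_j\|^2\le\sigma m^2\ell$. Thus $A(\ell)$ and $\|u_j(\ell)-K_\ell g_j\|$ tend to zero in $\mathbb Q$ probability as $\ell\to0$, uniformly in $j$.

Pick $b_2\in(b_1,b_*)$. By (6.4), (3.2) and (3.3), we can fix $\ell$ so that for all large $j$ the event

$$\mathcal G_j=\{A(\ell)\le1,\ \mathcal C(u_j(\ell))\le b_2\}$$

has $\mathbb Q(\mathcal G_j)\ge1/2$. The Cauchy–Schwarz inequality then gives

$$\mathbb P(\mathcal G_j)\ge c_o:=\tfrac14\exp\Big(-\ell^{-1}\sum_lc_l^2\Big).$$

*Step 3: contradiction.* The number $b_2$ is good, with some integer $j_o$, and $\|u_j(\ell)\|\le m$. By the Markov property, $\mathbb P_{g_j}(A(\infty)\le1+j_o)\ge c_o/j_o$ for all large $j$ in the subsequence. This contradicts (6.3). $\square$

### 6.3. Proof of Theorem 6.1

*Item (i).* Lemma 6.4, conservation of energy and the strong Markov property give

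$$\mathbb P_g\big(\tau(l(j_o+1))<\infty\big)\le(1-1/j_o)^l,\qquad l=1,2,\dots$$

This proves the exponential bound.

For the rate, let $y_1,y_2,\dots$ be independent, uniform on $(0,y_o)$ and independent of the medium. Put $T_0=0$ and $T_j=\tau(y_1+\dots+y_j)$. Let $G=\sup_{\|g\|\le m}G_g$. Uniformly in $g$,

$$\mathbb P_g(T_j<\infty)\le Ce^{-cj},\qquad\mathbb P_g(z<T_1<\infty)\le\frac{G(z)}{y_o},\qquad\mathbb E_g\int_z^\infty\mathbf 1_{t<T_1}\,dA\le G(z).$$

The first bound follows from the exponential bound, and the second by integrating over $y_1$.

Suppose that $t>z$ and $T_j\le t<T_{j+1}$. Then either $t-T_j>z/(j+1)$, or $T_{i+1}-T_i>z/(j+1)$ for some $i<j$. Also, $A$ increases by at most $y_o$ on $[T_j,T_{j+1})$. By the strong Markov property, each of these $j+1$ alternatives contributes at most $Ce^{-cj}G(z/(j+1))$ to $\mathbb E_g\int_z^\infty dA$. Lemma 6.3 now gives

$$\mathbb E_g\int_z^\infty dA\le C\sum_{j\ge0}(j+1)e^{-cj}\Big(1+\frac z{j+1}\Big)^{1-\kappa}\le C(1+z)^{1-\kappa}.$$

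*Item (ii).* Since $A(\infty)<\infty$ almost surely, we can define

$$u_+=u(0)+i\lambda\int_0^\infty U_s^*N(u(s))\,ds .$$

By (2.8), $\|u(z)-U_zu_+\|\le|\lambda|\,(A(\infty)-A(z))$, and (i) applies.

*Item (iii).* We may assume $z\ge2$. By (2.8), $\|u(z)-U_{z/2,z}u(z/2)\|\le|\lambda|\,(A(\infty)-A(z/2))$. Moreover $\sup_y\|v\|_{L^2(|x-y|<1)}\le C[v]_6$. Apply Lemma 5.1 conditionally on $\mathcal F_{z/2}$, with $t=0$ and $\alpha(6)=d/2$. $\square$

### 6.4. Proof of Theorem 6.2

We adapt the pairing argument of Glassey [17]. Let $m=\|u(0)\|>0$. Suppose that $u$ is asymptotically linear, or equivalently that $U_z^*u(z)$ converges, on an event $\mathcal G$ of probability $a>0$.

Given $\epsilon>0$, choose $s$ so large that $v(z)=U_{s,z}u(s)$ satisfies $\sup_{z\ge s}\|u(z)-v(z)\|\le\epsilon$ on an event $\mathcal G'\subset\mathcal G$ of probability at least $a/2$. The pairing $\langle v(z),u(z)\rangle=\langle U_s^*u(s),U_z^*u(z)\rangle$ is bounded by $m^2$ and converges on $\mathcal G'$. By (2.6) its derivative is $i\lambda\langle v,N(u)\rangle$. Hence

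$$\mathbb E\Big[\mathbf 1_{\mathcal G'}\operatorname{Re}\int_T^{2T}\langle v,N(u)\rangle\,dz\Big]\to0\qquad\text{as }T\to\infty. \tag{6.5}$$

The exponent $r=2/(2-p)$ is admissible, and $\alpha(r)=\kappa$. On $\mathcal G'$, Hölder's inequality gives

$$\operatorname{Re}\langle v,N(u)\rangle\ge\|v\|_{p+1}^{p+1}-C\epsilon\,m^{p-1}\|v\|_r .$$

By (5.3) and (3.1), $\mathbb E\int_T^{2T}\|v\|_r\,dz\le CT^{1-\kappa}$ for $T\ge\max(1,2s)$, with $C$ independent of $s$.

For the lower bound we use (2.7). Conditionally on $\mathcal F_s$, the mean intensity of $v(z)$ is an average of translates of $|U^o_{z-s}u(s)|^2$, by a random vector of mean square $O(z^3)$. The energy of any fixed free wave outside the ball of radius $z^{3/2}$ tends to zero. Therefore

$$\limsup_{z\to\infty}\mathbb E\int_{|x|>Lz^{3/2}}|v|^2dx\le Cm^2L^{-2},\qquad L\ge2 .$$

Choose $L$ in terms of $a$. For large $z$, with probability at least $1-a/4$, half of the energy of $v(z)$ then lies in the ball of radius $Lz^{3/2}$. Hölder's inequality on this ball gives

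$$\mathbb E\big[\mathbf 1_{\mathcal G'}\|v(z)\|_{p+1}^{p+1}\big]\ge cz^{-\kappa},$$

with $c$ independent of $\epsilon$ and $s$. For large $T$, the expectation in (6.5) is thus at least $(c-C\epsilon)T^{1-\kappa}$. Since $\kappa\le1$, this contradicts (6.5) when $\epsilon$ is small. $\square$

## 7. Summary

We analyzed subcritical nonlinear Schrödinger waves in a fixed, lossless, statistically homogeneous medium that is white in range. Conservation of energy and an irreducibility estimate show that the linear evolution spreads any wave over about $z^{2d}$ phase space modes. This gives decay that is uniform over $L^2$, which a homogeneous medium cannot provide. As a result, for $p>1+\frac4{3d}$ satisfying (2.1), every wave becomes linear at long range and no soliton survives, however weak the fluctuations.

Some cases remain open. For $d=1$ the powers $2\le p\le7/3$ lie between our two theorems. For $d\ge5$ we do not treat $d/(d-2)\le p<1+4/d$, and in no dimension do we treat the critical power $1+4/d$. Finally, Lemma 6.4 is proved by compactness, so we obtain no estimate of the lifetime of a soliton in terms of the strength of the noise.

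## Appendix A. Proof of Proposition 2.1

We use the stochastic Strichartz inequality [6, 20]. For admissible $r$, $1<p<\infty$ and progressively measurable $v$, it states that

$$\mathbb E\Big\|\sum_l\int_0^\cdot U^o_{\cdot-s}(e_lv(s))\,d\beta_l(s)\Big\|^p_{L^q(0,T;L^r)}\le C\,\mathbb E\Big(\int_0^T\sum_l\|e_lv\|^2ds\Big)^{p/2}.$$

This is Burkholder's inequality in the 2-smooth space $L^q(0,T;L^r)$, combined with (3.1). By (2.8), $\sup_{z\le T}\|v(z)\|\le\|v(0)\|+\int_0^T\|f\|$. Apply these bounds and (3.1), with $r=2p$, to the mild form of (2.5). Hölder's inequality in $z$ then gives (2.9) with $\gamma=1-p/q$.

For existence we truncate as in [11]. Let $|u|_z=\|u\|_{L^p(0,z;L^{2p})}$. Let $h_K$ be a Lipschitz cutoff equal to one on $[0,K]$ and zero beyond $2K$, and put $f_K(u)(z)=i\lambda h_K(|u|_z)N(u(z))$. Suppose that $|u'|_z$ reaches $2K$ no later than $|u|_z$ does, and write

$$f_K(u)-f_K(u')=i\lambda\big(h_K(|u|_z)-h_K(|u'|_z)\big)N(u)+i\lambda h_K(|u'|_z)\big(N(u)-N(u')\big).$$

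The first term is supported where $|u|_z\le2K$, and the second where both norms are at most $2K$. Hence $\int_0^T\|f_K(u)-f_K(u')\|\,dz\le C_K|u-u'|_T$.

By (2.9), the map from $u$ to the solution of (2.5) with source $f_K(u)$ is a contraction for the norm $(\mathbb E|u|_T^p)^{1/p}$, when $T$ is small in terms of $K$. Repeating on successive intervals solves the truncated equation globally. Its solution conserves energy by (2.6). The same estimate, with stopping, gives uniqueness. We thus have a solution of (1.1) up to $\lim_j\tau(j)$, where $\tau(j)$ is the first range at which $A=j$.

Apply (2.9) from $\tau(j)$, with the source cut off at $\tau(j+1)$. On $\{\tau(j)<\infty\}$ we obtain

$$\mathbb P\big(\tau(j+1)-\tau(j)\le T\,\big|\,\mathcal F_{\tau(j)}\big)\le CT^\gamma(\|g\|+|\lambda|)^p\le\tfrac12$$

for a fixed small $T$. Therefore $\tau(j)\to\infty$ almost surely.

The construction is jointly measurable in $g$ and the noise, so uniqueness implies the strong Markov property. Finally, by (2.3), $W(\xi,\eta-z\xi)u(z)$ solves (1.1) with the noise $dB(z,x+\eta-z\xi)$. This noise has the same law as $dB(z,x)$, and the transformation leaves $A$ unchanged. $\square$

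## Appendix B. Proof of Lemma 3.1

We follow the method used for refined Strichartz inequalities in [4, 26]. Let $v=U^o_\cdot g$ with $\|g\|\le m$. For a dyadic cube $Q$, let $g_Q$ and $v_Q$ be the parts with wave vectors in $Q$. Two cubes of the same side are *adjacent* if their closures meet.

Fix $a$ with $\frac{d+3}{d+1}<a<\frac{d+2}d$. Suppose that $Q,Q'$ have side $L$ and are not adjacent, but have adjacent parents. Tao's bilinear restriction theorem [25], after rescaling, states that

$$\|v_Qv_{Q'}\|_{L^a(\mathbb R^{1+d})}\le CL^{-\epsilon_o}\|g_Q\|\,\|g_{Q'}\|,\qquad\epsilon_o=\frac{d+2}a-d>0 .$$

For any dyadic $L_o$, the square $v^2$ is the sum of these products over $L\ge L_o$, plus the products over adjacent cubes of side $L_o$. Each cube has a bounded number of partners. The first sum therefore has $L^a$ norm at most $CL_o^{-\epsilon_o}m^2$.

From now on, norms are taken over $[0,T]\times\mathbb R^d$. The terms of the second sum have spatial spectra in cubes of side $2L_o$ whose doubles overlap boundedly. Let $P_i$ be smooth Fourier cutoffs adapted to these cubes. The map $(f_i)\mapsto\sum_iP_if_i$ is bounded from $\ell^1L^1$ to $L^1$, from $\ell^2L^2$ to $L^2$, and from $\ell^1L^\infty$ to $L^\infty$. Put $a_*=\min(a,a/(a-1))>1$. By interpolation and Bernstein's inequality, the second sum has $L^a$ norm at most

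$$C\Big(\sum_Q\|v_Q\|_{L^{2a}}^{2a_*}\Big)^{1/a_*}\le C(L_o,T,m)\sup_Q\|v_Q\|_{L^{2a}}^{2-2/a_*}.$$

Now take $g=g_j$. For any sequence $\zeta_j$ we have $W(\zeta_j)g_j\rightharpoonup0$, because by Fatou's lemma every weak limit has $\mathcal C=0$. Each value $|v_Q(z,x)|$ has the form $|\langle U^o_{-z}h,W(\zeta)g_j\rangle|$, where $h\in L^2$ depends only on $L_o$. The set $\{U^o_{-z}h:0\le z\le T\}$ is compact, so $\sup_Q\|v_Q\|_{L^\infty}\to0$. The $L^2$ norms are bounded, and hence $\sup_Q\|v_Q\|_{L^{2a}}\to0$.

Letting $j\to\infty$ and then $L_o\to\infty$, we conclude that $U^o_\cdot g_j\to0$ in $L^{2a}$. Finally, (3.1) bounds $U^o_\cdot g_j$ in $L^{p_1}(0,T;L^{r_1})$ for all $(p_1,r_1)$ near $(p,2p)$. Hölder's inequality between one of these spaces and $L^{2a}$ proves the lemma. $\square$

## Appendix C. Proof of the bound (5.1)

Write $Z=Z_1+Z_2$, where the terms collect the Poisson points in the two halves of $[0,s]$. Let $\varrho_i$ be the density of $Z_i$ plus an independent standard Gaussian vector in $\mathbb R^{2d}$. The left side of (5.1) is a constant multiple of $(\varrho_1*\varrho_2)(\xi,\eta)$.

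The characteristic function of $\varrho_i$ at $(y,-y')$ is

$$\exp\Big(-\frac{|y|^2+|y'|^2}2-\int_{I_i}D(y+t'y')\,dt'\Big),$$

where $I_i\subset[0,2s]$ is an interval of length $s/2$. On at least half of $I_i$ we have $|y+t'y'|\ge c(|y|+s|y'|)$. Indeed, if $|y|\ge4s|y'|$ this holds throughout. Otherwise $|y+t'y'|\ge s|y'|/8$ outside an interval of length $s/4$.

By (2.2), the integral is therefore at least $cs\min(1,|y|^2+s^2|y'|^2)$. Fourier inversion gives $\sup\varrho_i\le Cs^{-2d}$.

Put $|(\xi,\eta)|_s=s^{-1/2}|\xi|+s^{-3/2}|\eta|$. In these scaled coordinates $Z_i$ is centered, and its cumulants of order $l\ge2$ are $O(s^{1-l/2})$. Thus every moment of $|\cdot|_s$ under $\varrho_i$ is bounded uniformly in $s\ge1$. In the convolution $(\varrho_1*\varrho_2)(\zeta)$, one of the two arguments has $|\cdot|_s\ge|\zeta|_s/2$. Bounding the other density by its supremum and using Markov's inequality gives (5.1). $\square$
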